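\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\F}{\mathbf F_2}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\title{Upper bounds of Yang--Yau type for the expansion\\ and the spectral gap of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the expansion of a closed three-manifold $M$ of bounded geometry in terms of its volume $\abs M$ and its homology. Let $h$ be the Cheeger constant, $h_1$ the isoperimetric constant for filling curves modulo $2$, and $\beta=1+\dim H_1(M,\F)$. We prove that
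$$h^2h_1\abs M\le C\beta\log^2(2+\abs M/\beta),$$
which is optimal up to the logarithm. Hence the mod $2$ homology of expanding three-manifolds grows linearly with the volume, like the genus of expanding surfaces. A similar inequality holds for the first eigenvalues on functions and on co-exact $1$-forms. It involves the logarithm of the torsion, the first Betti number, and the covering radius of the lattice of integral harmonic $1$-forms. On integral homology spheres it bounds the first eigenvalue on $1$-forms by $\abs M^{-2/5}$, up to a logarithmic factor.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed, connected Riemannian three-manifold of volume $\abs M$. We always assume that $M$ has \emph{bounded geometry}: its sectional curvature lies in $[-1,1]$ and its injectivity radius is at least $1$. Every metric has this property after a dilation.

The expansion of $M$ is measured by two numbers. The first is the Cheeger constant $h(M)$. The second is
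$$
h_1(M)=\inf_z\frac{{\rm length}(z)}{{\rm Fill}(z)},\qquad {\rm Fill}(z)=\inf\{{\rm area}(\Sigma):\partial\Sigma=z\}.
$$
Here chains are Lipschitz chains with coefficients in $\F$, and $z$ runs over the null-homologous $1$-cycles with ${\rm Fill}(z)>0$. The spectral counterparts of $h$ and $h_1$ are the first positive eigenvalue $\lambda_{1,0}(M)$ on functions and the first eigenvalue $\lambda''_{1,1}(M)$ on co-exact $1$-forms. Their minimum $\lambda_{1,1}(M)$ is the first positive eigenvalue of the Hodge Laplacian on $1$-forms.

On a closed orientable surface $S$ of genus $\gamma$, the inequalities of Cheeger and of Yang and Yau \cite{YY} give
$$
\tfrac14h(S)^2\abs S\le\lambda_{1,0}(S)\abs S\le8\pi(1+\gamma).
$$
So the homology of a family of expanding surfaces grows linearly with the area. The problem studied here is whether the same holds in dimension three. Expansion in a single degree is not enough. The quantity $\lambda_{1,0}\abs M^{2/3}$ is unbounded on every three-manifold \cite{CD}, and there are arbitrarily large hyperbolic integral homology spheres with $\lambda_{1,1}''$ bounded below \cite{AAGLZ}.

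For simultaneous expansion, the closest work is that of Zung \cite{Zu}, which builds on Gromov's overlap theorem \cite{Gr}. Zung constructs rational homology spheres with a uniform spectral gap in all degrees, and he shows that expansion forces torsion. The spectral form of his inequality says that, for a rational homology sphere and every $k>0$,
\begin{equation}\label{zung}
\abs{H_1(M,\Z)}\ge c_k\left(\frac{\lambda_{1,0}\,(\lambda''_{1,1}\abs M)^{1/2}}{{\rm diam}(M)}\right)^k.
\end{equation}
He points out that this growth is only superpolynomial, whereas Bergeron, \c Seng\"un and Venkatesh \cite{BSV} obtain exponential growth for hyperbolic towers under suitable hypotheses. Moreover, \eqref{zung} requires the first homology to vanish over the field of coefficients. We know of no earlier bound of this kind without that restriction. Related results on covers and on filling constants can be found in \cite{KN,Ru}.

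In this paper we prove the linear bound for \emph{all} closed three-manifolds of bounded geometry, with coefficients in $\F$ (Theorem \ref{iso}), and we show that it is \emph{optimal} up to a logarithm (Theorem \ref{sharp}). The same method gives an eigenvalue estimate which is linear in the logarithm of the torsion and allows any first Betti number (Theorem \ref{spec}).

\subsection{Preliminary facts and notation}

We set
$$
b=\dim H_1(M,\F),\qquad b_1=\dim H_1(M,\R),\qquad T=\text{the torsion subgroup of }H_1(M,\Z).
$$
Let $\mathcal L$ be the lattice of harmonic $1$-forms with integer periods. Its covering radius for the $L^2$-norm is
$$
R(M)=\max\{{\rm dist}(\alpha,\mathcal L):\alpha\text{ a harmonic $1$-form}\},
$$
which is zero when $b_1=0$.

The proofs take place on a triangulation $X$ of $M$ with $n$ vertices, each lying on at most $D$ edges. The letters $c,C$ denote positive constants depending only on $D$. In statements about Riemannian manifolds they are universal.

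If $\theta$ is a mod $2$ cochain, $\abs\theta$ is the cardinality of its support. Real cochains carry the norms $\norm\cdot_p$ of the counting measure. We define the following invariants of $X$.
\begin{itemize}
\item $h(X)$ is the minimum of $\abs{\partial U}/\abs U$ over the vertex sets with $0<\abs U\le n/2$, where $\partial U$ is the set of edges leaving $U$.
\item $h_1(X)$ is the largest constant such that every mod $2$ coboundary $\zeta$ of degree $2$ can be written $\zeta=d\theta$ with $h_1(X)\abs\theta\le\abs\zeta$. This is the cocycle expansion in degree $1$, in the terminology of \cite{KN}.
\item $\lambda_{1,0}(X)$ and $\lambda''_{1,1}(X)$ are the least positive eigenvalues of $d^*d$ on real $0$-cochains and $1$-cochains.
\item $R(X)$ is the covering radius of the lattice of harmonic $1$-cochains with integer periods.
\end{itemize}
Testing on a single vertex or edge, and bounding the norm of $d$, one gets
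\begin{equation}\label{trivial}
h(X)\le D,\qquad h_1(X)\le D,\qquad\lambda_{1,0}(X)\le2D,\qquad\lambda_{1,1}''(X)\le3D.
\end{equation}
We identify $i$-cochains with $(3-i)$-chains of the dual cell complex. This is possible modulo $2$, and also over $\Z$ when $M$ is oriented. A $2$-cocycle is then a cycle of the dual graph, and a primitive of it is a filling.

The following comparison is standard (see \cite[Section 3]{Zu} for real coefficients). We prove the inequalities that we use.

\begin{prop}\label{compare}
There is a universal $D$ such that every $M$ of bounded geometry has a triangulation $X$ as above with $c\abs M\le n\le C\abs M$ and:
\begin{enumerate}
\item $h(M)\le Ch(X)$ and $\lambda_{1,0}(M)\le C\lambda_{1,0}(X)$;
\item $h_1(M)\le Ch_1(X)$;
\item $\lambda''_{1,1}(M)\le C\lambda''_{1,1}(X)$ and $R(X)\le CR(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
The manifold has a smooth triangulation of universally bounded degree whose simplices are uniformly bi-Lipschitz to a regular unit simplex (\cite{BDG}, see also \cite[Section 3]{Zu}). We take this for $X$. Let $\mathcal W$ be the Whitney map from cochains to forms. It is piecewise affine interpolation in degree $0$, it commutes with $d$, and it induces the de Rham isomorphism.

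(1) For $p=1,2$ and every constant $a$, one has $\norm{d\mathcal Wf}_{L^p}\le C\norm{df}_p$ and $\norm{\mathcal Wf-a}_{L^p}\ge c\norm{f-a}_p$. Take for $f$ the indicator function of an optimal set, or a first eigenfunction.

(2) A coboundary $\zeta$ is a null-homologous dual cycle of length at most $C\abs\zeta$. The Federer--Fleming deformation theorem modulo $2$ \cite[4.2.9, 4.2.26]{Fe} replaces any chain $\Sigma$ bounded by $\zeta$ with a dual cellular chain which has the same boundary and at most $C\,{\rm area}(\Sigma)$ cells. This gives the claim.

(3) We first show that, for every real $1$-cochain $\theta$ and every $F\in W^{1,2}(M)$,
\begin{equation}\label{whitney}
\min_f\norm{\theta-df}_2\le C\big(\norm{\mathcal W\theta-dF}_{L^2}+\norm{d\theta}_2\big).
\end{equation}
On the closed star of a vertex $v$, put $g_v(v)=0$ and $g_v(u)=\theta(vu)$. The cochain $\theta-dg_v$ vanishes on the edges through $v$, and equals $d\theta(vuu')$ on an edge $uu'$ of the link. Let $e_v$ be the right-hand side of \eqref{whitney}, computed on the star only. By the Poincar\'e inequality there is a number $f(v)$ such that $F-\mathcal Wg_v-f(v)$ has $L^2$-norm at most $Ce_v$ on the star.

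On a tetrahedron containing $u$ and $v$, the affine function $\mathcal Wg_v+f(v)-\mathcal Wg_u-f(u)$ is therefore bounded by $C(e_u+e_v)$. Its value at $u$ is $(\theta-df)(vu)$. Summing the squares gives \eqref{whitney}.

Now let $\theta$ be a first co-exact eigencochain. Some closed form lies within $L^2$-distance $C\lambda''_{1,1}(M)^{-1/2}\norm{d\theta}_2$ of $\mathcal W\theta$. Write this form as $\mathcal W\kappa+dF$, with $\kappa$ a cocycle, and apply \eqref{whitney} to $\theta-\kappa$. Since $\theta$ is orthogonal to all cocycles,
$$
1\le C\lambda''_{1,1}(X)\big(1+\lambda''_{1,1}(M)^{-1}\big).
$$
A fixed non-closed form supported in one tetrahedron shows that $\lambda''_{1,1}(M)\le C$, and the first inequality follows.

Finally, for every real cocycle $\theta$ there are an integral cocycle $k$ and a function $F$ with $\norm{\mathcal W(\theta-k)-dF}_{L^2}\le R(M)$. So \eqref{whitney} gives $R(X)\le CR(M)$.
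\end{proof}

We will also use the following elementary fact. For $m=2,3$, the function $s\mapsto s\log^m(2+n/s)$ is increasing up to a constant factor, and it changes by a bounded factor when $s$ or $n$ does.

\subsection{Statement of results}

\begin{thm}\label{iso}
Let $M$ be a closed three-manifold of bounded geometry, orientable or not, and let $\beta=1+\dim H_1(M,\F)$. Then
\begin{equation}\label{isoineq}
h(M)^2\,h_1(M)\,\abs M\le C\beta\log^2\Big(2+\frac{\abs M}\beta\Big).
\end{equation}
\end{thm}

For mod $2$ homology spheres, a bound of this kind can already be obtained by the overlap method of \cite{Gr,Zu}. The point of Theorem \ref{iso} is the linear dependence on the homology, with no assumption on the systoles. This dependence cannot be improved.

\begin{thm}\label{sharp}
For every integer $\beta\ge1$ and every $V\ge C\beta$, the connected sum of $\beta-1$ copies of $S^1\times S^2$ (the sphere if $\beta=1$) has a metric of bounded geometry and volume $V$ with
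$$
\min\{h,h_1\}\ge c\,(\beta/V)^{1/3}.
$$
\end{thm}

We then turn to the eigenvalues.

\begin{thm}\label{spec}
Let $M$ be a closed orientable three-manifold of bounded geometry, and set
$$
\tau=1+\log\abs T+b_1\log\big(2+\abs M+R(M)\big).
$$
Then
\begin{equation}\label{specineq}
\lambda_{1,0}(M)^{3/2}\,\lambda''_{1,1}(M)\,\abs M\le C\tau\log^3\Big(2+\frac{\abs M}\tau\Big).
\end{equation}
\end{thm}

We prove \eqref{isoineq} and \eqref{specineq} for an arbitrary triangulation $X$, with $n$ in place of $\abs M$ and with constants depending on $D$. The Riemannian statements then follow from Proposition \ref{compare}. Consequences are given in Sections \ref{isocons} and \ref{speccons}.

The proofs have two ingredients. In Section \ref{linking} we show that every spatial graph modelled on $K_{4,t}$ contains two disjoint subgraphs whose linking pairing has rank proportional to $t$, as soon as $t$ is large compared with $b$. This is a quantitative form of the intrinsic linking discovered by Conway and Gordon \cite{CG} and Sachs \cite{Sa}. It uses de Caen's bound for the rank of a tournament matrix \cite{dC}, which Fulek and Kyn\v cl \cite{FK} applied to drawings of $K_{3,t}$ on surfaces.

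In Section \ref{short} we draw such a graph at random along well-spread paths, and deduce that there are many short cycles with no small filling. Paths of low congestion were used to bound eigenvalues of graphs in \cite{BLR,KLPT}. Ours come from Bourgain's argument \cite{Bo} and duality, as in \cite{LLR}.

\section{Linking of graphs in a three-manifold}\label{linking}

All coefficients in this section are in $\F$. If $z,z'$ are disjoint null-homologous $1$-cycles in $M$, their linking number $\lk(z,z')$ is the intersection number of $z'$ with any chain bounded by $z$. It is well defined, bilinear and symmetric. For disjoint graphs $G,G'\subset M$, we denote by $\rank(G,G')$ the rank of the pairing $\lk$ between the null-homologous cycles of $G$ and those of $G'$.

A \emph{$t$-frame} is a graph $K$ made of four disjoint trees $T_1,\dots,T_4$ and $t$ further vertices $x_1,\dots,x_t$, each joined to each tree by exactly one edge. Contracting the trees gives $K_{4,t}$. For $I\subset\{1,\dots,t\}$ and $a\in\{1,2,3\}$, we define two disjoint subgraphs:
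\begin{itemize}
\item $G_a(I)$ is spanned by $T_a$, $T_4$ and the $x_i$ with $i\in I$;
\item $G'_a(I)$ is spanned by the other two trees and the $x_i$ with $i\notin I$.
\end{itemize}
We call an embedding of $K$ in $M$ \emph{flat at the vertices} if its edges are smooth arcs which, near each vertex, are distinct radii of an embedded disk. By general position, every continuous map $K\to M$ can be uniformly approximated by such embeddings.

\begin{prop}\label{ranklink}
Let a $t$-frame be embedded in $M$, flat at the vertices, and let $I$ be a uniformly random subset of $\{1,\dots,t\}$. Then
$$
\E\sum_{a=1}^3\rank\big(G_a(I),G'_a(I)\big)\ge\frac{t-1}{16}-6b-2.
$$
\end{prop}

\subsection{A lemma on tournament matrices}

\begin{lemma}\label{tournament}
Let $A$ be a $t\times t$ matrix over $\F$ with $A_{ij}+A_{ji}=1$ for all $i\ne j$. If $I$ is a uniformly random set of indices, the submatrix $A[I,I^c]$ has expected rank at least $(t-1)/16$.
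\end{lemma}

\begin{proof}
Choose an invertible submatrix $A[I_0,J_0]$, with $I_0\cap J_0=\emptyset$, of maximal size $r$. Let $U$ be the set of the remaining $t-2r$ indices, and put
$$
B=A[U,J_0]\,A[I_0,J_0]^{-1}A[I_0,U].
$$
For distinct $i,j\in U$, the matrix $A[I_0\cup\{i\},J_0\cup\{j\}]$ is singular, so $B_{ij}=A_{ij}$. Thus $B+B^{\top}$ is the sum of the identity and the all-ones matrix, and has rank at least $t-2r-1$. Since $B$ has rank at most $r$, we get $r\ge(t-1)/4$.

The matrix $A[I\cap I_0,J_0]$ has rank $\abs{I\cap I_0}$. Condition on $I\cap I_0$, and fix that many independent columns. Each of them belongs to $I^c$ with probability $1/2$. So the expected rank of $A[I,I^c]$ is at least $r/4$.
\end{proof}

\subsection{Proof of Proposition \ref{ranklink}}

Co-orient the disks at the vertices, and join them by thin bands along the edges, adding a half twist where the co-orientations do not match. This gives a two-sided surface $\Sigma$ containing $K$. For a cycle $z$ of $K$, let $z^\pm$ be its two push-offs from $\Sigma$.

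On the null-homologous cycles of $K$ consider the Seifert form $S(z,w)=\lk(z,w^+)$. It equals $\lk(z,w)$ when $z$ and $w$ are disjoint. Moreover $S(w,z)=\lk(z,w^-)$, and $w^++w^-$ bounds $w\times[-1,1]$. Hence
\begin{equation}\label{seifert}
S(z,w)+S(w,z)=z\cdot w,
\end{equation}
where the right-hand side is the intersection number on $\Sigma$.

Let $\xi\in\F^t$ have even weight. For $1\le a\le4$, there is a unique chain $s_a(\xi)$ with boundary $\sum\xi_ix_i$ which is carried by $T_a$ and the edges joining $T_a$ to the $x_i$. It depends linearly on $\xi$. We obtain cycles
$$
z_a(\xi)=s_a(\xi)+s_4(\xi),\qquad a=1,2,3.
$$
Let $\Lambda\subset\F^t$ be the space of even vectors for which these three cycles are null-homologous in $M$. Its codimension is at most $3b+1$. For $\xi,\eta\in\Lambda$ define
$$
Q(\xi,\eta)=\sum_{\substack{1\le a,a'\le3\\ a\ne a'}}S\big(z_a(\xi),z_{a'}(\eta)\big)=\sum_{a=1}^3S\big(z_a(\xi),z_a'(\eta)\big),
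$$
where $z'_a(\eta)$ is the sum of the two chains $s_{a'}(\eta)$ with $a'\notin\{a,4\}$.

The first sum is taken over a symmetric set of pairs, so \eqref{seifert} gives
$$
Q(\xi,\eta)+Q(\eta,\xi)=\sum_{a=1}^3z_a(\xi)\cdot z'_a(\eta).
$$
The cycles $z_a(\xi)$ and $z'_a(\eta)$ meet only at the vertices $x_i$ with $\xi_i=\eta_i=1$. At such a vertex, the three values of $a$ correspond to the three ways of splitting the four edges into two pairs. For exactly one of them, the pairs alternate in the cyclic order on $\Sigma$. Therefore
\begin{equation}\label{parity}
Q(\xi,\eta)+Q(\eta,\xi)=\sum_i\xi_i\eta_i.
\end{equation}

The form $Q_0(\xi,\eta)=\sum_{i<j}\xi_i\eta_j$ also satisfies \eqref{parity} on even vectors. So $Q+Q_0$ is symmetric on $\Lambda$, and it extends to a symmetric form on $\F^t$. It follows that $Q$ is the restriction of a form whose matrix $A$ satisfies the hypothesis of Lemma \ref{tournament}.

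Let $\Lambda_I$ be the space of vectors of $\Lambda$ supported in $I$. The restriction of $Q$ to $\Lambda_I\times\Lambda_{I^c}$ has rank at least $\rank A[I,I^c]-2(3b+1)$. For such $\xi$ and $\eta$, the cycle $z_a(\xi)$ lies in $G_a(I)$ and $z'_a(\eta)$ lies in $G'_a(I)$. So this restriction is a sum of three forms of ranks at most $\rank(G_a(I),G'_a(I))$. Taking expectations ends the proof. \qed

\section{Short cycles with no small filling}\label{short}

Let $p\in\{1,2\}$, let $q$ be the dual exponent, and set
$$
\ell=\frac2{h(X)}\quad\text{if }p=1,\qquad\ell=\Big(\frac2{\lambda_{1,0}(X)}\Big)^{1/2}\quad\text{if }p=2.
$$
By \eqref{trivial} we have $\ell\ge c$. If $x,x'$ are independent uniform vertices, every function $f$ satisfies
\begin{equation}\label{poincare}
\E\abs{f(x)-f(x')}\le\ell\,n^{-1/p}\norm{df}_p.
\end{equation}
For $p=1$ this follows from the co-area formula, and for $p=2$ from $\E\abs{f(x)-f(x')}^2=2\,{\rm Var}f$.

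Both upper bounds will be deduced from the next statement.

\begin{prop}\label{key}
There is $c_0>0$, depending only on $D$, with the following property. Let $t\ge200(b+1)$ be an integer, put $L=\log(2+n/t)$, and assume that
\begin{equation}\label{sparse}
t\ell^2L^2\le c_0n.
\end{equation}
Then there exist a weight $m\ge0$ on the edges and a vector space $Z$ of mod $2$ coboundaries of degree $2$ such that:
\begin{enumerate}
\item $\norm m_q\le C\ell L\,n^{-1/p}$;
\item $\abs\zeta\le Ct\ell L$ for all $\zeta\in Z$;
\item at most $2^{1-t/800}\abs Z$ elements of $Z$ have a primitive $\theta$ with $\sum_{e\in\supp\theta}m(e)<1$.
\end{enumerate}
\end{prop}

We call \emph{cheap} the coboundaries which have a primitive as in (3).

\subsection{Random paths}

By a path we mean a simple edge path of $X$, possibly reduced to one vertex.

\begin{lemma}\label{paths}
Let $j\ge1$, and let $x,y_1,\dots,y_j$ be independent uniform vertices. Given these vertices, one can choose a random path $P$ from $x$ to $Y=\{y_1,\dots,y_j\}$ in such a way that the function $\mu_j(v)=\Prob(v\in P)$ satisfies
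$$
\norm{\mu_j}_q\le C\ell\,n^{-1/p}\log(2+n/j).
$$
\end{lemma}

\begin{proof}
The functions $\mu_j$ which can be obtained form a compact convex set. By the minimax theorem, it is enough to show that
\begin{equation}\label{dual}
\E\min_P\sum_{v\in P}w(v)\le C\ell\log(2+n/j)
\end{equation}
for every $w\ge0$ with $\norm w_p=n^{1/p}$. Give the edge $uv$ the length $w(u)+w(v)$, and let $\delta$ be the resulting pseudo-distance. The left-hand side of \eqref{dual} is at most $1+\E\,\delta(x,Y)$. By \eqref{poincare},
\begin{equation}\label{lip}
\E\abs{f(x)-f(x')}\le D\ell\quad\text{whenever $f$ is $1$-Lipschitz for $\delta$}.
\end{equation}

For each vertex $x$, rank all the vertices by their distance from $x$, breaking ties in a fixed way. Let $r_i(x)$ be the distance to the vertex of rank $2^i$, with $r_i(x)=\infty$ if $2^i>n$. Put
$$
\rho_i(x,x')=\min\Big\{\max\{r_i(x),r_i(x')\},\ \tfrac12\delta(x,x')\Big\},
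$$
so that $0=\rho_0\le\rho_1\le\dots$

Fix $i\ge1$. Let $A$ contain each vertex independently with probability $2^{-i}$, and let $f_A=\delta(\cdot,A)$, with $f_\emptyset=0$. Suppose that $\rho_i>\rho_{i-1}$ at $(x,x')$ and that, say, $r_i(x)\ge r_i(x')$. The open ball of radius $\rho_i$ about $x$ has fewer than $2^i$ vertices. The closed ball of radius $\rho_{i-1}$ about $x'$ has at least $2^{i-1}$ vertices, and the two balls are disjoint. So $A$ misses the first ball and meets the second with probability at least $\frac14(1-e^{-1/2})>\frac1{12}$. In all cases, therefore,
$$
\rho_i(x,x')-\rho_{i-1}(x,x')\le12\,\E_A\abs{f_A(x)-f_A(x')}.
$$
Together with \eqref{lip}, this gives $\E\rho_i(x,x')\le12D\ell\,i$ for all $i\ge0$.

Let $k$ be the smallest rank of $y_2,\dots,y_j$ as seen from $x$, with $k=n+1$ if $j=1$. Then $k$ is independent of $(x,y_1)$, and $\E k\le1+n/j$. For $\sigma=\lceil\log_2k\rceil$ we have
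$$
\delta(x,Y)\le\min\{r_\sigma(x),\delta(x,y_1)\}\le2\rho_\sigma(x,y_1).
$$
Hence $\E\,\delta(x,Y)\le24D\ell\,\E\sigma\le24D\ell\,(1+\log_2(1+n/j))$, which proves \eqref{dual}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

\emph{Step 1: a random frame.} Choose independent uniform vertices $x_i$ and $y^a_i$, for $1\le i\le t$ and $1\le a\le4$. Using Lemma \ref{paths}, with choices which are independent given these vertices, join
\begin{itemize}
\item $y^a_{j+1}$ to $\{y_1^a,\dots,y_j^a\}$, for each $a$ and $1\le j<t$;
\item $x_i$ to $\{y_1^a,\dots,y^a_t\}$, for each $a$ and $i$.
\end{itemize}
Regard the $5t$ labelled points as distinct abstract vertices. Regard each path as an abstract edge, ending at the first of the allowed labels which lies at its endpoint. This defines a $t$-frame $K$ and a map $\psi$ from $K$ to the $1$-skeleton of $X$.

For fixed $I$ and $a$, the graphs $G=G_a(I)$ and $G'=G'_a(I)$, with their maps to $X$, are independent. Each has at most $4t$ edges and at most $t$ independent cycles. In each, the expected number of paths through a vertex $v$ is at most
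$$
\mu(v)=2\sum_{j<t}\mu_j(v)+2t\mu_t(v).
$$
Since $\log(2+n/j)\le L+\log(t/j)$ and $\sum_{j\le t}\log(t/j)\le t$, Lemma \ref{paths} and H\"older's inequality give
\begin{equation}\label{load}
\norm\mu_q\le Ct\ell L\,n^{-1/p},\qquad\norm\mu_2\le Ct\ell L\,n^{-1/2},\qquad\norm\mu_1\le Ct\ell L.
\end{equation}

Let $W$ be the set of vertices of $X$ lying on $\psi(G)$, and let $\nu$ be the number of edges of $G'$ whose paths meet $W$. By independence, \eqref{load} and \eqref{sparse}, for $c_0$ small enough,
\begin{equation}\label{collisions}
\E\abs W\le\norm\mu_1,\qquad\E\nu\le\norm\mu_2^2\le t/200.
\end{equation}

\smallskip
\emph{Step 2: a pairing of large rank.} Let $Z_W$ be the space of mod $2$ coboundaries supported on the triangles having a vertex in $W$. Let $N'$ be the space of mod $2$ cycles of $G'$ whose image is null-homologous. Define
$$
\Phi:Z_W\to(N')^*,\qquad\Phi(d\theta)(z')=\theta(\psi z').
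$$
This does not depend on the choice of the primitive $\theta$, because cocycles vanish on boundaries. The map $\Phi$ depends only on $W$ and on $(G',\psi|_{G'})$, and its rank is at most $t$.

Let $\Omega$ be the union of the closed dual $3$-cells of the vertices of $W$. A path with all its vertices in $W$ lies in the interior of $\Omega$, and a path with no vertex in $W$ is disjoint from $\Omega$. For each of the finitely many outcomes $(K,\psi)$, fix an embedding $\phi$ of $K$, flat at the vertices. We take it homotopic to $\psi$ by a homotopy so small that these two properties persist along it, for all $I$ and $a$.

Let $z$ be a cycle of $G$ with null-homologous image. Inside $\Omega$, the cycle $\phi z$ is homologous to a dual cellular cycle, and this is an element $d\theta$ of $Z_W$. If $z'\in N'$ uses none of the $\nu$ exceptional edges, then
$$
\lk(\phi z,\phi z')=\theta(\psi z')=\Phi(d\theta)(z').
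$$
Such cycles $z'$ form a subspace of codimension at most $\nu$ in $N'$. Hence
$$
\rank(\phi G,\phi G')\le\rank\Phi+\nu.
$$

Since $t\ge200(b+1)$, the lower bound in Proposition \ref{ranklink} is at least $3t/100$. Averaging it over the outcomes, we can fix $I$ and $a$ such that $\E\rank(\phi G,\phi G')\ge t/100$. Then $\E\rank\Phi\ge t/200$ by \eqref{collisions}. So $\rank\Phi\ge t/400$ with probability at least $1/400$.

On the other hand, $\abs W>800\norm\mu_1$ with probability at most $1/800$. As $W$ and $G'$ are independent, we can fix a set $W$ such that
\begin{equation}\label{goodW}
\abs W\le800\norm\mu_1,\qquad\Prob_{G'}\big(\rank\Phi\ge t/400\big)\ge1/800.
\end{equation}
We take $Z=Z_W$. Assertion (2) follows from \eqref{load}.

\smallskip
\emph{Step 3: counting the cheap coboundaries.} By the entropy bound for binomial sums, there is a universal $\kappa>0$ such that $\sum_{i\le\kappa t}\binom{4t}i\le2^{t/800}$ for all $t$. Define
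$$
m(uv)=\frac{2000}{\kappa t}\big(\mu(u)+\mu(v)\big).
$$
Assertion (1) follows from \eqref{load}.

Let $Z_0$ be the set of cheap elements of $Z$, and fix for each $\zeta\in Z_0$ a primitive $\theta_\zeta$ as in (3). The expected number of edges of $G'$ whose paths use an edge of $\supp\theta_\zeta$ is at most $\kappa t/2000$. Say that $\zeta$ is \emph{light} for $G'$ if this number is at most $\kappa t$. Each $\zeta\in Z_0$ fails to be light with probability at most $1/2000$. So the probability that more than half of $Z_0$ fails to be light is at most $1/1000$. By \eqref{goodW}, there is a $G'$ for which $\rank\Phi\ge t/400$ and at least half of $Z_0$ is light.

The functional $\Phi(\zeta)$ is determined by the vector $(\theta_\zeta(\psi e))_e$, indexed by the edges of $G'$. If $\zeta$ is light, this vector has at most $\kappa t$ non-zero entries. So $\Phi$ takes at most $2^{t/800}$ values on light elements. Each fibre of $\Phi$ has at most $2^{-t/400}\abs Z$ elements. Therefore
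$$
\tfrac12\abs{Z_0}\le2^{t/800}\,2^{-t/400}\abs Z,
$$
which is assertion (3). \qed

\section{Upper bounds for the isoperimetric constants}

\subsection{Proof of Theorem \ref{iso}}

Take $p=1$ and $t=1600\beta$. Since $\ell=2/h(X)$, it is enough to prove that
\begin{equation}\label{isogoal}
h_1(X)\,n\le Ct\ell^2L^2.
\end{equation}
If \eqref{sparse} fails, this follows from $h_1(X)\le D$.

Otherwise Proposition \ref{key} applies, and at most half of the elements of $Z$ are cheap. Let $\zeta\in Z$ be one which is not. Then $\abs\zeta\le Ct\ell L$, while every primitive $\theta$ of $\zeta$ satisfies
$$
1\le\norm m_\infty\abs\theta\le\frac{C\ell L}n\abs\theta.
$$
These two inequalities give \eqref{isogoal}. \qed

\subsection{Proof of Theorem \ref{sharp}}

A dilation by $s\ge1$ preserves bounded geometry, multiplies the volume by $s^3$, and divides $h$ and $h_1$ by $s$. So it suffices to find a metric of volume comparable to $\beta$ with $h,h_1\ge c$. For $\beta\le3$ any fixed metric of bounded geometry will do.

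For $\beta\ge4$, take a cubic graph with $2\beta-4$ vertices from a family of expanders. Fix a block diffeomorphic to $S^3$ minus three balls, with three isometric product collars at its boundary. Gluing copies of it along the graph gives the required connected sum, which has bounded geometry if the block is large enough. The $L^1$ Poincar\'e inequality on pairs of adjacent blocks, together with the expansion of the graph, gives $h\ge c$.

Let $z$ be a null-homologous mod $2$ cycle. By the co-area formula, we can choose a cross-section sphere in each neck so that $z$ meets these spheres in at most $C\,{\rm length}(z)$ points altogether. It meets each sphere an even number of times. Join the points in pairs by arcs in the spheres. This writes $z$ as a sum of cycles, of total length at most $C\,{\rm length}(z)$, each contained in one slightly enlarged block. An enlarged block is a fixed compact simply connected manifold, so it satisfies a linear filling inequality by the deformation theorem. Hence $h_1\ge c$. \qed

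\subsection{A few consequences}\label{isocons}

\begin{cor}\label{linear}
Let $M$ be a closed three-manifold of bounded geometry, and put $a=h(M)^2h_1(M)$. Then
$$
1+\dim H_1(M,\F)\ge\frac{c\,a}{\log^2(2+1/a)}\,\abs M.
$$
In particular, if $\abs{M_i}\to\infty$ while $h(M_i)$ and $h_1(M_i)$ stay bounded below, then $\dim H_1(M_i,\F)$ grows linearly with $\abs{M_i}$.
\end{cor}

\begin{proof}
Put $s=\abs M/\beta$. Theorem \ref{iso} reads $as\le C\log^2(2+s)$. Since $\log^2(2+s)\le C\sqrt{2+s}$, we first obtain $2+s\le C(2+1/a)^2$. We then substitute this bound in the logarithm.
\end{proof}

The same proof applies to triangulations of bounded degree. Thus triangulated three-manifolds with sublinear mod $2$ homology are never cocycle expanders over $\F$ in both degrees $0$ and $1$.

Theorems \ref{iso} and \ref{sharp} also determine the best possible expansion, up to a logarithm.

\begin{cor}
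Let $V\ge C\beta$. Among closed three-manifolds of bounded geometry with $\abs M=V$ and $1+\dim H_1(M,\F)=\beta$, one has
$$
c\Big(\frac\beta V\Big)^{1/3}\le\sup_M\ \min\{h(M),h_1(M)\}\le C\Big(\frac\beta V\Big)^{1/3}\log^{2/3}\Big(2+\frac V\beta\Big).
$$
\end{cor}

We do not know whether the logarithm can be removed. Section \ref{linking} is a parity argument, and we make no claim about coefficients modulo an odd prime.

\section{Upper bounds for the first eigenvalues}

\subsection{Proof of Theorem \ref{spec}}

The first step turns an $L^2$ estimate into an integral filling. The quantity under the square root below is the discrete form of the one that Colbois, El Soufi, Ilias and Savo \cite{CEIS} obtain from the Hodge decomposition of a magnetic potential. As in that paper, the harmonic part will then be reduced modulo the integral lattice. The rounding is the usual co-area argument in codimension one.

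\begin{lemma}\label{round}
Let $k$ be an integral $1$-cochain with harmonic part $\alpha$, and let $m\ge0$ be a weight on the edges. There is an integral cochain $k'$ with $dk'=dk$ and
$$
\sum_em(e)\abs{k'(e)}\le\norm m_2\Big(\norm\alpha_2^2+\frac{\norm{dk}_2^2}{\lambda''_{1,1}(X)}\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Write $k=\theta+df$ with $\theta$ co-closed. Then $\theta-\alpha$ is co-exact, so
$$
\norm\theta_2^2\le\norm\alpha_2^2+\norm{dk}_2^2/\lambda_{1,1}''(X).
$$
For $s\in[0,1]$, put
$$
k_s=k-d\lfloor f+s\rfloor=\theta+d\{f+s\},
$$
where $\{\cdot\}$ is the fractional part. The integer $k_s(e)$ differs from $\theta(e)$ by less than $1$, so it does not take values of opposite signs as $s$ varies. Its mean over $s$ is $\theta(e)$. Hence $\int_0^1\abs{k_s(e)}\,ds=\abs{\theta(e)}$. By the Cauchy--Schwarz inequality, some $k_s$ has the required property.
\end{proof}

Orient $M$, and let $\tau$ now be computed with $n$ and $R=R(X)$. A mod $2$ cocycle $\zeta$ of degree $2$ is a subgraph of the dual graph with even degrees. Orienting it along Euler tours, we fix an integral cocycle $\tilde\zeta$ with values in $\{0,\pm1\}$ which reduces to $\zeta$. Note that $\norm{\tilde\zeta}_2^2=\abs\zeta\le Cn$.

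\begin{lemma}\label{parts}
The mod $2$ cocycles of degree $2$ can be divided into at most $e^{C_1\tau}$ parts, with $C_1$ depending only on $D$, so that the following holds. If $\zeta,\zeta'$ are in the same part, then $\tilde\zeta-\tilde\zeta'=dk$ for an integral cochain $k$ whose harmonic part has norm at most $2$.
\end{lemma}

\begin{proof}
The closed balls of radius $R$ about the lattice points cover the space of harmonic $1$-cochains, which is connected. So the lattice is generated by its vectors of norm at most $2R$. Choose $b_1$ independent ones, $\alpha_1,\dots,\alpha_{b_1}$.

By Poincar\'e duality, the real cohomology class of $\tilde\zeta$ is determined by the integers $\langle\tilde\zeta\cup\alpha_i,[M]\rangle$. These are bounded in absolute value by $C\norm{\tilde\zeta}_2\norm{\alpha_i}_2\le CR\sqrt n$. The torsion of $H^2(X,\Z)$ is isomorphic to $T$. Hence the cocycles $\tilde\zeta$ fall into at most $\abs T(1+CR\sqrt n)^{b_1}$ integral classes.

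In each class fix an element $\tilde\zeta_0$, and write $\tilde\zeta-\tilde\zeta_0=dk_\zeta$ with $k_\zeta$ integral. After adding an integral cocycle to $k_\zeta$, we may assume that its harmonic part has norm at most $R$. The ball of radius $R$ is covered by at most $(1+2R)^{b_1}$ unit balls. We subdivide each class according to a unit ball containing this harmonic part, and take $k=k_\zeta-k_{\zeta'}$.
\end{proof}

We now take $p=2$ and $t=\lceil C_2\tau\rceil$. Since $b\le b_1+\log_2\abs T$, we can choose $C_2$, depending only on $D$, so that
$$
t\ge200(b+1)\qquad\text{and}\qquad2^{1-t/800}<e^{-C_1\tau}.
$$
As $\ell^2=2/\lambda_{1,0}(X)$, it is enough to prove that
\begin{equation}\label{specgoal}
\lambda''_{1,1}(X)\,n\le Ct\ell^3L^3.
\end{equation}
If \eqref{sparse} fails, this follows from \eqref{trivial} and $\ell L\ge c$.

Otherwise, let $m$ and $Z$ be given by Proposition \ref{key}. One of the parts of Lemma \ref{parts} contains at least $e^{-C_1\tau}\abs Z$ elements of $Z$, which is more than the number of cheap elements. Fix $\zeta'\in Z$ in this part. There is then a $\zeta\in Z$ in the same part such that $\zeta+\zeta'$ is not cheap.

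The cochain $k$ given by Lemma \ref{parts} satisfies
$$
\norm{dk}_2^2\le2\abs\zeta+2\abs{\zeta'}\le Ct\ell L.
$$
Let $k'$ be given by Lemma \ref{round}. Its reduction modulo $2$ is a primitive of $\zeta+\zeta'$, so $\sum_em(e)\abs{k'(e)}\ge1$. Therefore
$$
1\le\norm m_2^2\Big(4+\frac{Ct\ell L}{\lambda''_{1,1}(X)}\Big)\le\frac{C\ell^2L^2}n\cdot\frac{t\ell L}{\lambda''_{1,1}(X)},
$$
where the term $4$ has been absorbed using \eqref{trivial}. This is \eqref{specgoal}. \qed

\subsection{A few consequences}\label{speccons}

\subsubsection{Homology spheres}

When $b_1=0$ the covering radius plays no role, and Theorem \ref{spec} gives the following.

\begin{cor}\label{spheres}
Let $M$ be a rational homology three-sphere of bounded geometry, and let $\tau=1+\log\abs{H_1(M,\Z)}$. Then
$$
\lambda_{1,1}(M)\le C\Big(\frac\tau{\abs M}\Big)^{2/5}\log^{6/5}\Big(2+\frac{\abs M}\tau\Big).
$$
In particular, $\lambda_{1,1}(M)\le C\abs M^{-2/5}\log^{6/5}(2+\abs M)$ on every integral homology sphere of bounded geometry.
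\end{cor}

For comparison, combine \eqref{zung} with the usual estimate ${\rm diam}(M)\le C\lambda_{1,0}^{-1/2}\log(2+\abs M)$. This gives the exponent $1/4$ in place of $2/5$, and a power of $\abs{H_1(M,\Z)}$ in place of its logarithm. Large round spheres show that the best exponent is at most $2/3$. We have not determined it.

\subsubsection{Manifolds with positive first Betti number}

There are arbitrarily large hyperbolic three-manifolds with $\lambda_{1,1}$ bounded below and with large $b_1$ \cite{AAGLZ}. Theorem \ref{spec} shows that such a gap always has a homological cost. Inverting \eqref{specineq} as in the proof of Corollary \ref{linear}, we get the following.

\begin{cor}
Let $M$ be a closed orientable three-manifold of bounded geometry, and put $a=\lambda_{1,0}(M)^{3/2}\lambda''_{1,1}(M)$. Then
$$
1+\log\abs T+b_1\log\big(2+\abs M+R(M)\big)\ge\frac{c\,a}{\log^3(2+1/a)}\,\abs M.
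$$
\end{cor}

For example, suppose that $\abs{M_i}\to\infty$ and that $\lambda_{1,1}(M_i)$ is bounded below. If $b_1(M_i)=o(\abs{M_i}/\log\abs{M_i})$ and $R(M_i)$ is polynomially bounded in $\abs{M_i}$, then the torsion grows exponentially. These two conditions play the part of the hypotheses on Betti numbers and cycle complexity in \cite{BSV}. Our spectral hypothesis is stronger than theirs, but the manifolds need be neither hyperbolic nor covers of a fixed manifold.

\end{document}
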